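\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Intermittent solutions of the Benjamin--Ono equation]{Intermittent solutions of the Benjamin--Ono equation and the failure of unconditional uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we show that unconditional uniqueness fails for the Benjamin--Ono equation in $L^2$, and in $H^s$ for all small $s>0$, on both the line and the circle. Every smooth initial datum, including zero, has a continuum of distributional solutions in $C_tH^s_x$. On the circle the same is true in $C_tL^2_x$ for every square integrable datum, and there are nonzero solutions with compact support in time. Conservation of the $L^2$ norm does not restore uniqueness. These results hold for the dispersion $\partial_x|D|^\alpha$ whenever $0<\alpha<5/4$. The solutions are built by convex integration from intermittent blobs carried by a high frequency linear wave.
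\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and Background}
We study real valued solutions of
\begin{equation}\label{eq:BO}
\partial_tu+\partial_x\big(u^2-|D|^\alpha u\big)=0,\qquad D=-i\partial_x,
\end{equation}
on $X=\R$ or $X=\T=\R/2\pi\Z$. The case of main interest is $\alpha=1$. This is the Benjamin--Ono (BO) equation, a completely integrable model for long internal waves in deep water. The case $\alpha=2$ is the Korteweg--de Vries (KdV) equation.

Building on the gauge transform of Tao \cite{Tao}, Ionescu and Kenig \cite{IK} and Molinet \cite{Mol} proved that BO is globally well-posed in $H^s$ for $s\ge0$, on $\R$ and $\T$ respectively. G\'erard, Kappeler, and Topalov \cite{GKT} and Killip, Laurens, and Vi\c{s}an \cite{KLV} extended the flow to the whole subcritical range $s>-1/2$. In these theorems the solution is singled out as a limit of smooth solutions, or as an element of an auxiliary space.

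However, \eqref{eq:BO} makes sense for every $u\in C_tL^2_x$. One may therefore ask whether a datum in $H^s$, $s\geq 0$, has only one solution in $C_tH^s_x$. This property is called \emph{unconditional uniqueness}. For KdV it holds for every $s\ge0$; see Zhou \cite{Zhou} and Babin, Ilyin, and Titi \cite{BIT}. For BO it was proved for $s>1/4$ on the line by Molinet and Pilod \cite{MoP}, for $s>1/6$ on the circle by Kishimoto \cite{Kish}, and for $s>3-\sqrt{33/4}\approx0.128$ on both by Mosincat and Pilod \cite{MP}. Whether it extends down to $L^2$, as it does for KdV, has to our knowledge remained open. We show that it does not.

On the topic of counterexamples, Christ \cite{Christ} constructed non-unique generalized solutions of periodic dispersive equations in Sobolev spaces of negative order. The work closest to ours is that of Gismondi, Ma, Pathak, and Radu \cite{GMPR}, who use convex integration to obtain non-uniqueness for KdV in $C_tL^p_x$, $p<2$, together with analogues for generalized KdV. See also Pathak \cite{Pathak} for stationary KdV and Peng \cite{Peng} for the cubic Schr\"odinger equation. These constructions work in spaces where the nonlinearity need not be integrable, so they rely on an extended notion of solution. For a semilinear wave equation with quadratic derivative terms, non-uniqueness was obtained by Qu and Zhang \cite{QZ}. Our solutions have $u^2\in C_tL^1_x$, and they lie in spaces where BO is well-posed.

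Our starting point is the construction of Gismondi and Radu \cite{GR} for the stationary surface quasi-geostrophic equation. Their increment is the product of a slow amplitude, a periodic array of intermittent blobs, and a plane wave. The blob is not required to solve any equation. Only the slow part of the quadratic interaction has to be correct, because the rest is small in a weak norm. We use an increment of the same form, and let the blobs travel at the group velocity of the plane wave. For BO it is
$$
w=\sqrt2\,a(t,x)\,\phi\big(N(x+2\lambda t)\big)\cos(\lambda x+\lambda^2t),\qquad 1\ll N\ll\lambda,
$$
where $\phi>0$ has mean square one and small mean. The slow part of $w^2$ is $a^2$, and it cancels the old error. Three further observations lead to solutions in $L^2$.

First, the remaining part of $w^2$ is far from resonant. Rather than leaving it in a weak norm, we remove it pointwise with correctors of size $O(1/\lambda)$. One of these is the second harmonic of the classical Stokes expansion. The other is a temporal corrector of the kind introduced by Buckmaster and Vicol \cite{BV}. Travelling intermittent profiles have been used in this way in \cite{BCV}, \cite{MS}, and \cite{BCK}.

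Second, the packets must change their amplitude as they cross $a$. The group velocity $2\lambda$ is compensated by the derivative in the nonlinearity, so this costs an error of size $|\partial_xa|\,\phi$. By intermittency it is small in $L^1$. For KdV the same error is $\lambda$ times larger, and the construction breaks down, as it must.

Third, a square can only cancel an error of one sign, and there is no pressure to adjust that sign. A similar difficulty is discussed in \cite{LQZZ} for compressible flow, where the error is kept small in $L^\infty_x$. Ours is large in $L^\infty_x$ and changes sign. We dominate it by a positive multiple of $\phi$. Since this majorant travels with the blobs, it can be added to the error at the price of one more small corrector.

\subsection{Main Result}

\begin{definition}[\textbf{Weak solutions}]\label{def:weak}
Let $J$ be an interval. A real valued $u\in C(J;L^2(X))$ is a weak solution of \eqref{eq:BO} if
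$$
\iint\big(u\,\partial_t\psi+u^2\,\partial_x\psi-u\,|D|^\alpha\partial_x\psi\big)\,dx\,dt=0
$$
for every smooth $\psi$ with compact support in the interior of $J\times X$.
\end{definition}

We write $H^\infty=\bigcap_sH^s$.

\begin{theorem}[\textbf{Failure of unconditional uniqueness}]\label{thm:main}
Let $0<\alpha<5/4$ and $X\in\{\R,\T\}$. There is $s_0=s_0(\alpha)>0$ such that the following hold.
\begin{enumerate}
\item[(a)] For every $f\in H^\infty(X)$ there are $T>0$ and a continuum of distinct weak solutions $u\in C([0,T];H^{s_0})$ with $u(0)=f$.
\item[(b)] There is a subset of $H^{s_0}(X)$, dense in $L^2(X)$, each element of which is the initial datum of two distinct weak solutions in $C([0,T];H^{s_0})$, for some $T>0$, that both have constant $L^2$ norm.
\item[(c)] On $\T$ there is a nonzero weak solution $u\in C(\R;H^{s_0})$ which vanishes for $t\notin(0,1)$.
\item[(d)] For every $f\in L^2(\T)$ and $T>0$ there is a continuum of distinct weak solutions $u\in C([0,T];L^2)\cap C((0,T];H^{s_0})$ with $u(0)=f$.
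\end{enumerate}
In particular, unconditional uniqueness for the Benjamin--Ono equation fails in $H^s(\R)$ and in $H^s(\T)$ for all $0\le s\le s_0(1)$.
\end{theorem}

\begin{remark}
When $\alpha=1$, these solutions can be continued past $T$ by the global flow of \cite{IK,Mol}, which preserves $H^{s_0}$ and the $L^2$ norm. The theorem also holds for the intermediate long wave equation; see Remark \ref{rem:ILW}.
\end{remark}

\begin{remark}
The exponent $s_0$ is small and we have not optimized it. We do not determine the exact threshold for BO, which lies between $s_0(1)$ and $3-\sqrt{33/4}$. Nor do we know whether the bound $\alpha<5/4$ is sharp.
\end{remark}

\subsection{Outline of Paper}
Section \ref{sec:2} contains weighted multiplier estimates and the construction of the blobs. Section \ref{sec:3} introduces subsolutions and states a general approximation result, Theorem \ref{thm:flex}. In Section \ref{sec:4} we state the inductive proposition and deduce Theorems \ref{thm:flex} and \ref{thm:main} from it. The inductive proposition is proved in Section \ref{sec:5}.

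\section{Background Theory and Technical Lemmas}\label{sec:2}

Functions on $\T$ are identified with periodic functions on $\R$. Integrals with no indicated domain are over $X$, and $\nabla=(\partial_t,\partial_x)$. Unless stated otherwise, the constants in $\lesssim$ depend only on $\alpha$ and on the number of derivatives taken. We put
$$
p(\xi)=\xi|\xi|^\alpha,\qquad \cL=\partial_t-ip(D)=\partial_t-\partial_x|D|^\alpha .
$$
The operator $\cL$ commutes with complex conjugation. To treat both domains at once we use the weight
$$
\omega(x)=1\quad\text{on }\T,\qquad \omega(x)=(1+x^2)^{-1}\quad\text{on }\R,
$$
and the norm $\|h\|_\omega=\sup|h|/\omega$. In both cases $\omega\le1$, $\omega\in L^1(X)$, $|\omega^{(j)}|\lesssim\omega$, and
\begin{equation}\label{eq:peetre}
\omega(x-y)\le2(1+y^2)\,\omega(x).
\end{equation}
If $m\in W^{2,1}(\R)$, the kernel of $m(D)$ is bounded by $C\|m\|_{W^{2,1}}(1+y^2)^{-1}$. The convolution of $(1+y^2)^{-1}$ with $\omega$ is at most $C\omega$. Hence
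\begin{equation}\label{eq:mult}
\|m(D)h\|_\omega\lesssim\|m\|_{W^{2,1}}\|h\|_\omega .
\end{equation}

\begin{lemma}[\textbf{Weighted bounds for the dispersion}]\label{lem:mult}
Let $\mu\ge1$, and let $h$ be smooth with $|\partial_x^jh|\le A\mu^j\omega$ for $0\le j\le12$.
\begin{enumerate}
\item[(a)] We have $|p(D)h|\lesssim A\mu^{1+\alpha}\omega$ and $\int p(D)h=0$.
\item[(b)] If $k\ge\mu^2$ is an integer, then
$$
\Big|e^{-ikx}p(D)\big(e^{ikx}h\big)-\sum_{j=0}^9\frac{p^{(j)}(k)}{j!}D^jh\Big|\lesssim Ak^{-1}\omega .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a smooth dyadic partition $1=\psi_0(\xi)+\sum_{n\ge1}\psi(2^{-n}\xi)$. Since $p''$ is locally integrable, $p\psi_0\in W^{2,1}$, and \eqref{eq:mult} bounds this piece. For $n\ge1$ and $j\in\{0,3\}$, the kernel of the symbol $\xi^{-j}p(\xi)\psi(2^{-n}\xi)$ is $2^{n(1+\alpha-j)}2^nk_j(2^ny)$, with $k_j$ a fixed Schwartz function. Applying it to $D^jh$ and using \eqref{eq:peetre}, we bound the $n$th piece by $CA\,2^{n(1+\alpha-j)}\mu^j\omega$. Use $j=0$ when $2^n\le\mu$ and $j=3$ otherwise, and sum in $n$. The integral vanishes because $p(0)=0$.

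(b) Define
$$
r(z)=z^{-10}\Big(p(1+z)-\sum_{j=0}^9\frac{p^{(j)}(1)}{j!}z^j\Big).
$$
This function is smooth away from $z=-1$, belongs to $W^{2,1}$ near $z=-1$, and satisfies $r^{(j)}(z)=O(|z|^{-1-j})$ at infinity. Thus $r,r'\in L^\infty$ and $r''\in L^1$. It follows that $m(\xi)=r(\xi/k)/(1+\xi^2)$ is bounded in $W^{2,1}$ uniformly in $k\ge1$. By the homogeneity of $p$, the expression to be estimated equals
$$
k^{\alpha-9}\,m(D)(1+D^2)D^{10}h .
$$
By \eqref{eq:mult} it is at most $CAk^{\alpha-9}\mu^{12}\omega\le CAk^{\alpha-3}\omega$.
\end{proof}

Our blobs are positive and control their own derivatives pointwise. This is what allows us to use them as majorants.

\begin{lemma}[\textbf{Positive intermittent blobs}]\label{lem:blob}
For each $\mu\ge1$ there is a smooth $2\pi$-periodic function $\phi$ such that
\begin{enumerate}
\item $\phi^2$ has mean $1$, and the mean $\bar\phi$ of $\phi$ satisfies $\bar\phi\lesssim\mu^{-1/2}$;
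\item $\mu^{-3/2}\lesssim\phi\lesssim\mu^{1/2}$ and $|\phi^{(j)}|\lesssim\mu^j\phi$ for all $j\ge0$;
\item the functions $\Phi_1(y)=\int_0^y(\phi-\bar\phi)$ and $\Phi_2(y)=\int_0^y(\phi^2-1)$ are periodic, and
$$
|\Phi_1^{(j)}|\lesssim\mu^{j-1/2},\qquad|\Phi_2^{(j)}|\lesssim\mu^j\qquad\text{for all }j\ge0 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma(y)=1+\mu^2\sin^2(y/2)$. On $[-\pi,\pi]$ it is comparable to $1+\mu^2y^2$, so the means of $\gamma^{-1}$ and $\gamma^{-2}$ are both comparable to $\mu^{-1}$. Let $\phi$ be the positive multiple of $\gamma^{-1}$ with mean square one. Then $\phi\simeq\mu^{1/2}\gamma^{-1}$, which gives (1) and the first part of (2).

We have $|\gamma'|\le\mu^2|\sin(y/2)|\le\mu\gamma$, and $|\gamma^{(j)}|\le\mu^2\le\mu^j\gamma$ for $j\ge2$. Differentiating $\gamma\phi=\text{const}$ gives the rest of (2) by induction. Finally, (3) follows from (1) when $j=0$ and from (2) when $j\ge1$.
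\end{proof}

\section{Convex Integration Scheme}\label{sec:3}

Following De Lellis and Sz\'ekelyhidi \cite{DLS}, we relax the equation by a nonnegative defect. Let $I$ be a bounded open interval, and let $\delta(t)$ be the distance from $t\in I$ to the endpoints of $I$.

\begin{definition}[\textbf{Subsolutions}]
A subsolution is a pair $(u,R)$ of real $C^1$ functions on $I\times X$, with $u\in C(I;H^1)$, $R\in C(I;L^1)$, and $R\ge0$, such that
\begin{equation}\label{eq:relaxed}
\partial_tu+\partial_x\big(u^2-|D|^\alpha u+R\big)=0
\end{equation}
in distributions. Its mass is $\cM(t)=\int(u^2+R)$. It is \emph{admissible} with constant $M$ if
\begin{equation}\label{eq:adm}
|u|+|\nabla u|\le M\delta^{-20},\qquad R+|\nabla R|\le M\delta^{-20}\omega,\qquad R\ge M^{-1}\delta^{20}\omega .
\end{equation}
\end{definition}

All our perturbations come from a potential. Let $(u,R)$ solve \eqref{eq:relaxed}. Let $W$ be real and smooth, and suppose that $W$ and each of its derivatives are $O(\omega)$ locally uniformly in time. Put
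\begin{equation}\label{eq:pert}
u^\sharp=u+\partial_xW,\qquad R^\sharp=R-\big(\cL W+2u\,\partial_xW+(\partial_xW)^2\big).
\end{equation}
Direct substitution shows that $(u^\sharp,R^\sharp)$ solves \eqref{eq:relaxed}. Moreover $(u^\sharp)^2+R^\sharp=u^2+R-\cL W$, so Lemma \ref{lem:mult}(a) gives
\begin{equation}\label{eq:mass}
\cM^\sharp=\cM-\frac{d}{dt}\int W .
\end{equation}
We will choose $W$ so that $R^\sharp$ is positive and small in $L^1$. Repeating this step proves the following result.

\begin{theorem}[\textbf{From subsolutions to solutions}]\label{thm:flex}
Let $0<\alpha<5/4$. There is $s_0(\alpha)\in(0,1)$ with the following property. For every admissible subsolution $(\bar u,\bar R)$ on $I$ and every $\epsilon>0$, there is a weak solution $u\in C(I;H^{s_0})$ such that
\begin{enumerate}
\item[(i)] $\|u(t)\|_{L^2}^2=\int(\bar u^2+\bar R)(t)$ for all $t\in I$;
\item[(ii)] $u-\bar u=\partial_xV$, where $\|V(t)\|_\omega\le\epsilon$ for all $t$, and $\|V(t)\|_\omega\to0$ as $\delta(t)\to0$;
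\item[(iii)] if $\int\bar R(t)=O(\delta(t))$ near an endpoint of $I$, then $\|(u-\bar u)(t)\|_{H^{s_0}}\to0$ at that endpoint.
\end{enumerate}
If two admissible subsolutions on $I$ agree for $t\le t_*$, then the corresponding solutions can be chosen to agree for $t\le t_*$.
\end{theorem}

\section{Inductive Proposition and Proof of Theorem \ref{thm:main}}\label{sec:4}

\begin{proposition}[\textbf{Inductive Proposition}]\label{prop:ind}
Let $0<\alpha<5/4$. There is $b=b(\alpha)\ge2$ with the following property. Let $(u_0,R_0)=(\bar u,\bar R)$ be admissible on $I$ with constant $M$. Let $\Lambda_0$ be large enough in terms of $\alpha$, $M$, and $I$, and set
$$
\Lambda_q=\Lambda_0^{\,b^q},\qquad\tau_q=\Lambda_q^{-1/40}.
$$
Then there are subsolutions $(u_{q+1},R_{q+1})$, each obtained from $(u_q,R_q)$ by \eqref{eq:pert} with a potential $W_{q+1}$, such that the following hold for all $q\ge0$. We write $w_{q+1}=\partial_xW_{q+1}$.
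\begin{enumerate}
\item\label{i:1} $W_{q+1}=0$ where $\delta\le2\tau_q$. Moreover $|W_{q+1}|\le\Lambda_q^{-1}\omega$ and $\int W_{q+1}=0$.
\item\label{i:2} Where $\delta\ge\tau_q$, we have
$$
|u_q|+|\nabla u_q|\le\Lambda_q,\qquad R_q+|\nabla R_q|\le\Lambda_q\,\omega,\qquad R_q\ge\Lambda_q^{-1}\omega .
$$
\item\label{i:3} $\int R_{q+1}\le\Lambda_q^{-1}+\mathbf 1_{\{\delta<4\tau_q\}}\int R_q$ at every time.
\item\label{i:4} $\|w_{q+1}\|_{L^2}^2\le\Lambda_q^{-1}+\int R_q$ and $\|w_{q+1}\|_{H^1}\le\Lambda_{q+1}$ at every time.
\item\label{i:5} For fixed $\alpha$, $I$, and $\Lambda_0$, and for any $t_*$, the restriction of $W_{q+1}$ to $\{t\le t_*\}$ is determined by that of $R_q$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:flex} using Proposition \ref{prop:ind}]
Take $\Lambda_0$ so large that also $2\tau_{q+1}\le\tau_q$ for all $q$ and $\sum_q\Lambda_q^{-1}\le\epsilon$. Let $q\ge1$. By Item \ref{i:1} we have $R_{q-1}=\bar R$ where $\delta<4\tau_{q-1}$. Items \ref{i:3} and \ref{i:4} therefore give
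\begin{equation}\label{eq:Rq}
\int R_q\le\Lambda_{q-1}^{-1}+\mathbf 1_{\{\delta<4\tau_{q-1}\}}\int\bar R,\qquad
\|w_{q+1}\|_{L^2}^2\le2\Lambda_{q-1}^{-1}+\mathbf 1_{\{\delta<4\tau_{q-1}\}}\int\bar R .
\end{equation}

Let $J\subset I$ be a set on which $\int\bar R\le C_J\delta$. Every compact subinterval is such a set, and so is a neighborhood of an endpoint as in (iii). On $J$, the right hand sides in \eqref{eq:Rq} are $O(\Lambda_{q-1}^{-1/40})$. We also have $\|w_{q+1}\|_{H^1}\le\Lambda_{q-1}^{b^2}$, so interpolation yields
$$
\sup_{t\in J}\|w_{q+1}(t)\|_{H^s}\le C\,\Lambda_{q-1}^{-(1-s)/80+b^2s},\qquad 0\le s\le1,
$$
with $C$ independent of $q$. The exponent is negative for $s=s_0:=(200b^2)^{-1}$. Hence $\sum_qw_{q+1}$ converges in $H^{s_0}$ and $R_q\to0$ in $L^1$, both uniformly on $J$.

Put $u=\bar u+\sum_qw_{q+1}\in C(I;H^{s_0})$. Then $u_q^2\to u^2$ in $L^1$, locally uniformly in time. Passing to the limit in \eqref{eq:relaxed} shows that $u$ is a weak solution. By \eqref{eq:mass} and Item \ref{i:1}, all the $(u_q,R_q)$ have the same mass, which gives (i). The function $V=\sum_qW_{q+1}$ satisfies
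$$
\|V(t)\|_\omega\le\sum_{q:\;2\tau_q<\delta(t)}\Lambda_q^{-1},
$$
which gives (ii). Each $w_{q+1}$ vanishes near the endpoints, so (iii) follows from the uniform convergence on $J$. For the last assertion, use the same $\Lambda_0$ for both subsolutions and apply Item \ref{i:5} inductively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In this proof constants may depend on $f$. In (a) and (b) we use the classical local existence theorem: for $f\in H^\infty(X)$ there are $T_0>0$ and a solution $v\in C^\infty([-T_0,T_0];H^\infty)$ with $v(0)=f$, and its $L^2$ norm is constant. This follows from the energy method, since $\partial_x|D|^\alpha$ is skew-adjoint and commutes with $\partial_x$; see \cite{ABFS}. The pair $(v,0)$ solves \eqref{eq:relaxed}.

\smallskip\noindent\emph{Part (a).} For $\kappa\in(0,1]$, let $(\bar u,\bar R)$ be obtained from $(v,0)$ by \eqref{eq:pert} with $W=-\kappa t^2\omega$. By Lemma \ref{lem:mult}(a),
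$$
\bar R=2\kappa t\,\omega+O(\kappa t^2\omega),\qquad|\nabla\bar R|=O(\omega).
$$
So there is $T>0$, independent of $\kappa$, such that $\kappa t\omega\le\bar R\le3\kappa t\omega$ on $I=(0,2T)$. This subsolution is admissible, and Theorem \ref{thm:flex} gives a solution $u$. By (iii), $u(t)\to f$ in $H^{s_0}$ as $t\to0$. By (i) and \eqref{eq:mass},
$$
\|u(t)\|_{L^2}^2=\|f\|_{L^2}^2+2\kappa t\int\omega .
$$
Different values of $\kappa$ thus give different solutions on $[0,T]$.

\smallskip\noindent\emph{Part (b).} Let $f\in H^\infty$, $\kappa\in(0,1]$, and $I=(-T,2T)$. Take a nonzero $\Theta\in C_c^\infty((0,T)\times X)$ with $\int\Theta\,dx=0$ at each time. For $j=0,1$, let $(\bar u_j,\bar R_j)$ be obtained from $(v,0)$ by \eqref{eq:pert} with
$$
W=-\kappa t\,\omega+j\Theta .
$$
We have $\bar R_0=\kappa\omega+O(\kappa|t|\omega)$. Choose $T$ small, and then multiply $\Theta$ by a small constant, so that $\bar R_j\ge\kappa\omega/2$ for $j=0,1$. Both subsolutions are admissible, and they agree for $t\le0$. By \eqref{eq:mass}, both have the constant mass $\|f\|_{L^2}^2+\kappa\int\omega$.

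Theorem \ref{thm:flex} gives solutions $u^{(j)}=\bar u_j+\partial_xV_j$ with constant $L^2$ norm and a common value $f_*\in H^{s_0}$ at $t=0$. They differ on $(0,T)$ when $\epsilon$ is small, because
$$
\iint\big(u^{(1)}-u^{(0)}\big)\partial_x\Theta=\iint(\partial_x\Theta)^2-\iint(V_1-V_0)\,\partial_x^2\Theta>0 .
$$
Finally, $f_*=f+\partial_xV_0(0)$, so
$$
\|f_*-f\|_{L^2}^2=\|f_*\|_{L^2}^2-\|f\|_{L^2}^2-2\int(f_*-f)f=\kappa\int\omega+2\int V_0(0)f' .
$$
This is as small as we like. Since $H^\infty$ is dense in $L^2$, part (b) follows.

\smallskip\noindent\emph{Part (c).} On $(0,1)\times\T$, the pair $\bar u=0$, $\bar R=t(1-t)$ is an admissible subsolution. The resulting solution is nonzero by (i), and tends to zero in $H^{s_0}$ at both endpoints by (iii). Its extension by zero is continuous in $L^2$, and is therefore a weak solution on $\R$.

\smallskip\noindent\emph{Part (d).} Let $P_n$ be the projection onto frequencies $|k|\le n$, and let $v_n$ solve the finite dimensional system
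$$
\partial_tv_n+\partial_x\big(P_n(v_n^2)-|D|^\alpha v_n\big)=0,\qquad v_n(0)=P_nf .
$$
The $L^2$ norm of $v_n$ is conserved, so $v_n$ is global, and each Fourier coefficient is Lipschitz in time uniformly in $n$. Along a subsequence, $v_n(t)\rightharpoonup v(t)$ in $L^2$ locally uniformly in $t\geq0$, and $v_n^2$ converges weakly to a measure $Q=Q_t\,dt$. The limit $v$ is weakly continuous, $v(0)=f$, and
$$
\partial_tv+\partial_x\big(Q-|D|^\alpha v\big)=0,\qquad Q\ge v^2,\qquad Q_t(\T)=\|f\|_{L^2}^2 .
$$

We now mollify at scales that shrink as $t\to0$. Fix $\rho\in C_c^\infty((0,1)\times(-1,1))$ with $\rho\ge0$ and unit integral. Put
$$
SF(t,x)=\iint F\big(t+t^9y_0,\;x+t^4y_1\big)\rho(y)\,dy,
$$
and define $S_0$ and $S_1$ in the same way with $y_0\rho$ and $y_1\rho$ in place of $\rho$. For $t>0$ these operators map distributions to smooth functions, and
$$
\partial_tSv=S\partial_tv+9t^8S_0\partial_tv+4t^3S_1\partial_xv .
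$$
Hence, for any constants $C_0$ and $\kappa$, equation \eqref{eq:relaxed} is solved by
$$
\bar u=Sv,\qquad\bar R=\big(SQ-(Sv)^2\big)+9t^8S_0Q+Z+(C_0+\kappa)t,
$$
where $Z=-9t^8S_0|D|^\alpha v-4t^3S_1v$.

Work on $I=(0,2T)$, with constants depending on $T$. The first term of $\bar R$ is nonnegative by Jensen's inequality, and the second because $y_0\rho\ge0$. For $S'\in\{S,S_0,S_1\}$ we have
$$
|S'v|\le Ct^{-2},\qquad\big|S'|D|^\alpha v\big|\le Ct^{-2-4\alpha}\le Ct^{-7},\qquad|S'Q|\le Ct^{-4},
$$
where the first two bounds follow from the Cauchy--Schwarz inequality in $x$. A derivative in $t$ or $x$ costs at most a further factor $Ct^{-9}$. In particular we can fix $C_0$ so that $|Z|\le C_0t$. Then, for every $\kappa>0$, we have $\bar R\ge\kappa t$ and the subsolution is admissible. Its mass is
$$
\|f\|_{L^2}^2+2\pi\kappa t+O(t),
$$
where the last term does not depend on $\kappa$.

Let $u$ be given by Theorem \ref{thm:flex}. As $t\to0$, we have $u(t)\to f$ in distributions by (ii), and $\|u(t)\|_{L^2}\to\|f\|_{L^2}$ by (i). So $u(t)\to f$ in $L^2$. By (i) again, different values of $\kappa$ give different solutions.
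\end{proof}

\section{Proof of Proposition \ref{prop:ind}}\label{sec:5}

For $q=0$, Item \ref{i:2} follows from \eqref{eq:adm} once $\Lambda_0\ge M^2$. Suppose that $(u_q,R_q)$ has been constructed and satisfies Item \ref{i:2}. We write $\Lambda=\Lambda_q$ and $\tau=\tau_q$. The potential $W_{q+1}$ will vanish where $\delta\le2\tau$, so all the estimates below are made on $\{\delta\ge\tau\}$.

Fix $\sigma$ with
\begin{equation}\label{eq:sigma}
\max(0,2\alpha-2)<\sigma<\tfrac12\min(1,\alpha).
\end{equation}
This is possible exactly because $0<\alpha<5/4$. With $b_1=b_1(\alpha)$ to be chosen later, set
$$
N=\lceil\Lambda^{12}\rceil,\quad\lambda=\lceil\Lambda^{b_1}\rceil,\quad\mu=\lambda^\sigma,\quad c=p'(\lambda)=(1+\alpha)\lambda^\alpha,\quad\nu=\max(1,\lambda^{\alpha-1}),
$$
and
$$
\varepsilon=\mu^2\lambda^{-\min(1,\alpha)}+\nu\mu^{-1/2}.
$$
By \eqref{eq:sigma} we have $\varepsilon\le2\lambda^{-\beta}$ for some $\beta=\beta(\alpha)>0$. We will often use
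\begin{equation}\label{eq:param}
\mu^2\le\lambda,\qquad\nu\le\mu^{1/2},\qquad\max\big(\mu^2\lambda^{-1},\ \mu^2\lambda^{-\alpha},\ \mu^{1+\alpha}\lambda^{-\alpha}\big)\le\varepsilon .
\end{equation}
The last bound holds for $\alpha\le1$ because $\mu^{1+\alpha}\le\mu^2$, and for $\alpha>1$ because $\mu^{\alpha-1}\le\lambda^{\alpha-1}$.

We write $A_1\lessapprox A_2$, or $A_1=O^*(A_2)$, if $|A_1|\le\Lambda^CA_2$ with $C$ depending only on $\alpha$. \emph{This exponent is never allowed to depend on $b_1$ or $b$.} Only derivatives of order at most $15$ are estimated.

\subsection{Construction of $W_{q+1}$}

Choose smooth cutoffs $\chi,\tilde\chi:I\to[0,1]$, with $j$th derivatives $O(\tau^{-j})$, such that
$$
\begin{aligned}
\chi&=0\ \text{ on }\{\delta\le3\tau\},&\qquad\chi&=1\ \text{ on }\{\delta\ge4\tau\},\\
\tilde\chi&=0\ \text{ on }\{\delta\le2\tau\},&\qquad\tilde\chi&=1\ \text{ on }\{\delta\ge3\tau\}.
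\end{aligned}
$$
On $\T$ put $\zeta=1$. On $\R$ put $\zeta(x)=\zeta_0(x/\Lambda^3)$, where $\zeta_0\in C_c^\infty(-2,2)$ takes values in $[0,1]$ and equals $1$ on $[-1,1]$. Let $\ell=\Lambda^{-6}$, and let $\rho_\ell$ be a nonnegative space-time mollifier at scale $\ell$, supported in $\{0\le t\le\ell,\ |x|\le\ell\}$. Define the amplitude
$$
a=(1-\Lambda^{-3})\,\chi\,\zeta\,\big(\rho_\ell*\sqrt{R_q}\big).
$$

\begin{lemma}[\textbf{Bounds for the amplitude}]\label{lem:a}
We have
\begin{gather}
R_q-a^2\ge\Lambda^{-4}\omega,\qquad\int(R_q-a^2)\le\mathbf 1_{\{\delta<4\tau\}}\int R_q+C\Lambda^{-2},\label{eq:a1}\\
|\partial_x(a^2)|\lesssim\Lambda^7\omega,\qquad|\partial_t^i\partial_x^ja|\lessapprox\omega .\label{eq:a2}
\end{gather}
\end{lemma}

\begin{proof}
By Item \ref{i:2}, $|\nabla\log R_q|\le\Lambda^2$. Since $\ell\le\tau$, it follows that $\rho_\ell*\sqrt{R_q}=(1+O(\Lambda^{-4}))\sqrt{R_q}$ on the support of $\chi$. For large $\Lambda$ this gives
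$$
(1-3\Lambda^{-3})\chi^2\zeta^2R_q\le a^2\le(1-\Lambda^{-3})R_q .
$$
Now \eqref{eq:a1} follows from $\Lambda^{-1}\omega\le R_q\le\Lambda\omega$ and $\int(1-\zeta^2)\omega\lesssim\Lambda^{-3}$.

Placing derivatives on the mollifier and the cutoffs gives $|\partial_t^i\partial_x^ja|\lesssim\ell^{-i-j}(\Lambda\omega)^{1/2}$. This implies \eqref{eq:a2}, because $\omega\gtrsim\Lambda^{-6}$ on the support of $\zeta$.
\end{proof}

Let $\phi$, $\Phi_1$, $\Phi_2$ be given by Lemma \ref{lem:blob}, and put
$$
y=N(x+ct),\qquad\varphi=\phi(y),\qquad B=a\varphi,\qquad\theta=\lambda x+\lambda^{1+\alpha}t .
$$
Since $N$ and $\lambda$ are integers, $\varphi$ and $e^{i\theta}$ are $2\pi$-periodic in $x$. Lemmas \ref{lem:blob} and \ref{lem:a} give
\begin{equation}\label{eq:B}
|\partial_x^jB|\lessapprox\mu^j\varphi\,\omega\lesssim\mu^{j+1/2}\omega,\qquad|\partial_x^j(B^2)|\lessapprox\mu^{j+1}\omega,\qquad|\partial_t(B^2)|\lessapprox\lambda^\alpha\mu^2\omega .
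\end{equation}
The weight $\omega$ changes by a bounded factor over each period of $\varphi$, so
\begin{equation}\label{eq:L1}
\nu\int\varphi\,\omega\lesssim\nu\bar\phi\lesssim\varepsilon .
\end{equation}
Integrating by parts once, and using $\varphi^2-1=N^{-1}\partial_x[\Phi_2(y)]$, we also obtain
\begin{equation}\label{eq:ibp}
\Big|\int B^2\cos2\theta\Big|\lessapprox\mu^2\lambda^{-1}\le\varepsilon,\qquad\Big|\int(B^2-a^2)\Big|\lesssim N^{-1}\Lambda^7\le\Lambda^{-5}.
\end{equation}

\begin{definition}[\textbf{The potential}]
Let $K=\Lambda^{C_1}\nu\,\tilde\chi(t)\,\omega(x)$, where $C_1=C_1(\alpha)$ is fixed in \eqref{eq:major} below. Define
$$
W^{(1)}=\frac{\sqrt2}{\lambda}B\sin\theta,\qquad W^{(2)}=\frac{B^2\sin2\theta}{(2^{1+\alpha}-2)\lambda^{1+\alpha}},\qquad W^{(3)}=-\frac{a^2\Phi_2(y)+K\Phi_1(y)}{cN}.
$$
With $\widetilde W=W^{(1)}+W^{(2)}+W^{(3)}$ and $g(t)=\int\widetilde W\big/\int\omega$, set
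$$
W_{q+1}=\widetilde W-g(t)\,\omega .
$$
\end{definition}

The term $W^{(1)}$ is the modulated blob. The terms $W^{(2)}$ and $W^{(3)}$ remove the oscillatory part of its square, the term containing $K$ corrects the sign of the new error, and $g\omega$ preserves the mass.

Put $G=a^2\Phi_2(y)+K\Phi_1(y)$. Since $\nu\le\mu^{1/2}$, Lemma \ref{lem:blob}(3) gives
\begin{equation}\label{eq:G}
|\partial_x^jG|\lessapprox\mu^j\omega .
\end{equation}
From \eqref{eq:param}, \eqref{eq:B}, and \eqref{eq:G} we get
\begin{equation}\label{eq:Wsmall}
|\widetilde W|\lessapprox\big(\mu^{1/2}\lambda^{-1}+\mu\lambda^{-1-\alpha}+\lambda^{-\alpha}\big)\omega\lesssim\varepsilon\mu^{-1/2}\omega,\qquad|g|\lessapprox\varepsilon\mu^{-1/2}.
\end{equation}
In the same way,
$$
\big|w_{q+1}-\sqrt2B\cos\theta\big|\lessapprox\big(\mu^{3/2}\lambda^{-1}+\mu\lambda^{-\alpha}+\varepsilon\mu^{-1/2}\big)\omega\lesssim\varepsilon\mu^{-1/2}\omega .
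$$
Since $|B|\lessapprox\mu^{1/2}\omega$ and $|u_q|\le\Lambda$, we conclude that
\begin{equation}\label{eq:square}
w_{q+1}^2=B^2+B^2\cos2\theta+O^*(\varepsilon\omega),\qquad2u_qw_{q+1}=2\sqrt2\,u_qB\cos\theta+O^*(\varepsilon\omega).
\end{equation}

\subsection{The new error}

Let $m\in\{1,2\}$, and let $h$ satisfy $|\partial_x^jh|\lessapprox\mu^{j+1}\omega$ for $j\le12$. By \eqref{eq:B}, both $B$ and $B^2$ do. Lemma \ref{lem:mult}(b) with $k=m\lambda$, together with $\mu\le\lambda$, gives
\begin{equation}\label{eq:expand}
\cL\big(he^{im\theta}\big)=e^{im\theta}\Big[\partial_th+i\big(m-m^{1+\alpha}\big)\lambda^{1+\alpha}h-i\sum_{j=1}^9\frac{p^{(j)}(m\lambda)}{j!}D^jh+O^*(\omega)\Big].
\end{equation}
Note that $|p^{(j)}(m\lambda)|\lesssim\lambda^{1+\alpha-j}$.

\smallskip\noindent\texttt{Linear error:} Take $m=1$ and $h=B$ in \eqref{eq:expand}. The term of order $\lambda^{1+\alpha}$ vanishes. The time derivative and the term $j=1$ combine to
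$$
(\partial_t-c\partial_x)B=\varphi\,(\partial_t-c\partial_x)a=O^*(\lambda^\alpha\varphi\,\omega),
$$
so no derivative falls on the blob. Each term with $j\ge2$ is $O^*(\lambda^{1+\alpha-j}\mu^j\varphi\omega)$, and this is $O^*(\lambda^\alpha\varphi\omega)$ because $\mu^2\le\lambda$. Taking imaginary parts and using $\varphi\gtrsim\mu^{-3/2}\ge\lambda^{-1}$, we find
\begin{equation}\label{eq:LW1}
|\cL W^{(1)}|\lessapprox\big(\lambda^{\alpha-1}\varphi+\lambda^{-1}\big)\omega\lesssim\nu\varphi\,\omega .
\end{equation}
We group this term with the main interaction with $u_q$, and put
$$
E=\cL W^{(1)}+2\sqrt2\,u_qB\cos\theta .
$$
Then $|E|\lessapprox\nu\varphi\omega$, and $E=0$ where $\delta\le3\tau$. Neither $E$ nor this bound involves $K$. We can therefore fix $C_1=C_1(\alpha)$ so that
\begin{equation}\label{eq:major}
|E|\le K\varphi .
\end{equation}

\smallskip\noindent\texttt{Oscillation error:} Take $m=2$ and $h=B^2$ in \eqref{eq:expand}. The leading term in the bracket is $-i(2^{1+\alpha}-2)\lambda^{1+\alpha}B^2$. By \eqref{eq:B}, all the others are $O^*(\lambda^\alpha\mu^2\omega)$. Taking imaginary parts,
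\begin{equation}\label{eq:LW2}
\cL W^{(2)}=-B^2\cos2\theta+O^*(\mu^2\lambda^{-1}\omega)=-B^2\cos2\theta+O^*(\varepsilon\omega).
\end{equation}
Next,
$$
\partial_tG=cN\big[a^2(\varphi^2-1)+K(\varphi-\bar\phi)\big]+\partial_t(a^2)\,\Phi_2(y)+\partial_tK\,\Phi_1(y),
$$
and the last two terms are $O^*(\omega)$. By \eqref{eq:G} and Lemma \ref{lem:mult}(a), $p(D)G=O^*(\mu^{1+\alpha}\omega)$. Also $K\bar\phi\lessapprox\varepsilon\omega$. Dividing by $-cN$ and using \eqref{eq:param}, we obtain
\begin{equation}\label{eq:LW3}
\cL W^{(3)}=a^2-B^2-K\varphi+O^*(\varepsilon\omega).
\end{equation}

\smallskip\noindent\texttt{Mass error:} By Lemma \ref{lem:mult}(a) and \eqref{eq:Wsmall},
\begin{equation}\label{eq:LW4}
\cL(g\omega)=g'\omega+O^*(\varepsilon\omega),\qquad g'\int\omega=\int\cL\widetilde W .
\end{equation}
Insert \eqref{eq:LW1}, \eqref{eq:LW2}, and \eqref{eq:LW3} into the last integral. The terms $\cL W^{(1)}$ and $K\varphi$ are controlled by \eqref{eq:L1}, and the terms $B^2\cos2\theta$ and $a^2-B^2$ by \eqref{eq:ibp}. This gives
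\begin{equation}\label{eq:gprime}
g'=O(\Lambda^{-5})+O^*(\varepsilon).
\end{equation}

\smallskip
Only finitely many exponents $C$ have appeared in the symbols $\lessapprox$ and $O^*$, and none of them depends on $b_1$. Since $\varepsilon\le2\Lambda^{-\beta b_1}$, we now fix $b_1=b_1(\alpha)$ so large that $\Lambda^C\varepsilon\le\Lambda^{-5}$ for all of them.

Define $(u_{q+1},R_{q+1})$ by \eqref{eq:pert} with $W=W_{q+1}$. When we add \eqref{eq:square}, \eqref{eq:LW2}, and \eqref{eq:LW3}, the terms $B^2$ and $B^2\cos2\theta$ cancel. With \eqref{eq:LW4} and \eqref{eq:gprime}, we arrive at
\begin{equation}\label{eq:new}
R_{q+1}=(R_q-a^2)+(K\varphi-E)+F,\qquad|F|\lesssim\Lambda^{-5}\omega .
\end{equation}
The first term is at least $\Lambda^{-4}\omega$ by \eqref{eq:a1}, and the second is nonnegative by \eqref{eq:major}. Hence, for $\Lambda_0$ large,
\begin{equation}\label{eq:pos}
R_{q+1}\ge\tfrac12\Lambda^{-4}\omega\qquad\text{on }\{\delta\ge\tau\}.
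\end{equation}
Where $\delta\le2\tau$ we have $R_{q+1}=R_q\ge0$. The potential $W_{q+1}$ is smooth and each of its derivatives is $O(\omega)$. So $(u_{q+1},R_{q+1})$ is a subsolution.

\subsection{Proof of Items \ref{i:1} and \ref{i:5}}
Both $a$ and $K$ vanish where $\delta\le2\tau$, and hence so does $W_{q+1}$. By \eqref{eq:Wsmall} and the choice of $b_1$, we have $|W_{q+1}|\lesssim\Lambda^{-5}\omega$. The integral of $W_{q+1}$ is zero by the definition of $g$. This proves Item \ref{i:1}.

The only ingredient of $W_{q+1}(t,\cdot)$ that depends on the subsolution is $a(t,\cdot)$. It is determined by the values of $R_q$ at times in $[t-\ell,t]$, which proves Item \ref{i:5}.

\subsection{Proof of Item \ref{i:2}}
All the parameters are now bounded by powers of $\Lambda$ that depend only on $\alpha$. The definition of $W_{q+1}$ therefore gives $|\partial_t^i\partial_x^jW_{q+1}|\le\Lambda^C\omega$ for $i\le2$ and $j\le13$, with $C=C(\alpha)$. Apply Lemma \ref{lem:mult}(a), with $\mu=1$, to $W_{q+1}$ and to its first derivatives. Using \eqref{eq:pert} and the bound on $|u_q|+|\nabla u_q|$, we obtain $C_2=C_2(\alpha)\ge1$ such that
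\begin{equation}\label{eq:crude}
|w_{q+1}|+|\nabla w_{q+1}|+|R_{q+1}-R_q|+|\nabla(R_{q+1}-R_q)|\le\Lambda^{C_2}\omega .
\end{equation}
Set $b=C_2+5$. Then \eqref{eq:pos}, \eqref{eq:crude}, and the inductive hypothesis give Item \ref{i:2} at level $q+1$ on $\{\delta\ge\tau_q\}$.

On $\{\tau_{q+1}\le\delta\le\tau_q\}$ no perturbation has yet been made, so $(u_{q+1},R_{q+1})=(\bar u,\bar R)$ there. The required bounds follow from \eqref{eq:adm}, since
$$
M\tau_{q+1}^{-20}=M\Lambda_{q+1}^{1/2}\le\Lambda_{q+1}.
$$

\subsection{Proof of Items \ref{i:3} and \ref{i:4}}
Both items are trivial where $\delta\le2\tau$. Elsewhere, \eqref{eq:major} and \eqref{eq:L1} give
$$
\int(K\varphi-E)\le2\int K\varphi\lessapprox\varepsilon .
$$
Integrating \eqref{eq:new} and using \eqref{eq:a1}, we find
$$
\int R_{q+1}\le\mathbf 1_{\{\delta<4\tau\}}\int R_q+C\Lambda^{-2}.
$$
This gives Item \ref{i:3} for $\Lambda_0$ large. Next, by \eqref{eq:square}, \eqref{eq:ibp}, and $a^2\le R_q$,
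$$
\int w_{q+1}^2=\int a^2+O(\Lambda^{-5})\le\int R_q+\Lambda^{-1}.
$$
Finally, \eqref{eq:crude} gives $\|w_{q+1}\|_{H^1}\lesssim\Lambda^{C_2}$, so that $\|w_{q+1}\|_{H^1}\le\Lambda_{q+1}$. This proves Item \ref{i:4}, and with it Proposition \ref{prop:ind}.\qed

\begin{remark}\label{rem:ILW}
In a suitable moving frame, the intermediate long wave equation with depth $d>0$ is \eqref{eq:BO} with $|D|^\alpha$ replaced by $D\coth(dD)$. This adds to $p(\xi)=\xi|\xi|$ the odd function
$$
p_1(\xi)=\frac{2\xi|\xi|}{e^{2d|\xi|}-1}\in W^{2,1}(\R).
$$
By \eqref{eq:mult}, Lemma \ref{lem:mult}(a) remains valid for $p+p_1$. By \eqref{eq:mult} and \eqref{eq:Wsmall}, the extra term $p_1(D)W_{q+1}$ in $R_{q+1}$ is $O^*(\varepsilon\omega)$ once $\Lambda_0$ is large in terms of $d$. The proof of Theorem \ref{thm:main} is otherwise unchanged.
\end{remark}

\end{document}
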